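\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
\newcommand{\ghr}{g_{\mathrm{hr}}}

\begin{document}

\title[Homotopy-ribbon genus and topological four-genus]{Knots whose homotopy-ribbon genus exceeds their topological four-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct knots whose homotopy-ribbon genus exceeds their topological four-genus by an arbitrarily large amount. In particular, the topological slice-ribbon conjecture does not extend from discs to surfaces of higher genus.
\end{abstract}

\maketitle

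\section{Introduction}

Fox asked whether every slice knot is ribbon~\cite{Fox}. In the topological category, the ribbon condition is replaced by a condition on fundamental groups that goes back to Casson and Gordon~\cite{CG1}. A connected, oriented, locally flat surface~$F\subset B^4$ with boundary a knot~$K$ is \emph{homotopy ribbon} if
\[\pi_1(S^3\setminus K)\longrightarrow\pi_1(B^4\setminus F)\]
is surjective. The least genus of such a surface is the \emph{homotopy-ribbon genus}~$\ghr(K)$. It is at least the topological four-genus~$\gtop(K)$. The topological slice-ribbon conjecture predicts that the two invariants vanish for the same knots, see~\cite{FT} and~\cite[Problem~4.22]{Kirby}.

The slice-ribbon problem for arbitrary genus asks whether the two invariants are always equal. To our knowledge, it has been open. Casson and Gordon~\cite{CG2} and Friedl~\cite{Friedl} proved obstructions that use surjectivity, but we know of no knot for which these have separated the two invariants. The standard constructions of locally flat surfaces cannot separate them either. Surfaces obtained from Alexander-trivial subgroups of the Seifert form~\cite{BFLL} have complements with cyclic fundamental group, by work of Feller and Lewark~\cite{FL1}, and the discs of Friedl and Teichner~\cite{FT} are homotopy ribbon as well.

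In this article, we solve the problem in the negative.

\begin{thm}
\label{main}
There is an integer~$g$ with the following property. For every positive integer~$n$, there exists a knot~$K_n$ with
\[\gtop(K_n)\le gn\qquad\text{and}\qquad \ghr(K_n)\ge gn+\frac n5.\]
\end{thm}

For the upper bound, we use the idea with which Liechti found divide knots of topological four-genus one~\cite{Liechti}, building on~\cite{BFLL}. One writes down a large submodule on which the form has a zero block facing invertible blocks, and removes this submodule with Freedman's disc theorem~\cite{Free,FQ}. The remaining entries never have to be computed. Liechti works over~$\Z[t^{\pm1}]$. We work over the group ring of a solvable group~$G$ in which the knot group has as its image a \emph{proper} subgroup~$H$.

The lower bound takes three steps, which we describe for~$n=1$. A signature argument in the style of Casson, Gordon and Gilmer~\cite{CG2,Gilmer} shows that, for a homotopy-ribbon surface of genus~$g$, all small solvable quotients of the group of its complement come from~$H$. A count of twisted Betti numbers shows that this group surjects onto~$H$. Finally, the surjection lifts to a Heisenberg extension of~$H$, which contradicts the first step. Our own surface escapes the contradiction because the map~$\HH_2(H)\to\HH_2(G)$ is zero.

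\begin{cor}
There are knots for which no genus-minimising locally flat surface in~$B^4$ is homotopy ribbon. The difference~$\ghr-\gtop$ is unbounded.
\end{cor}

\begin{remark}
Our construction adds handles in an essential way, and we do not estimate the constant~$g$. Theorem~\ref{main} decides neither the conjecture for discs nor the smooth problem in any genus.
\end{remark}

\noindent
\textbf{Organisation}. Section~\ref{basics} introduces the group~$H$ and computes twisted Betti numbers of surface exteriors. Section~\ref{proof} contains the proof of Theorem~\ref{main}.

\section{The twisted cohomology of a surface exterior}
\label{basics}

Surfaces in~$B^4$ are connected, oriented and locally flat, and their boundary is a knot. They have trivial normal bundles~\cite[Section~9.3]{FQ}. The exterior~$X$ of a surface~$F$ of genus~$g$ satisfies~$\chi(X)=2g$ and~$\HH_1(X)=\Z$, and~$\HH_2(X)\cong\Z^{2g}$ is generated by tori~$\gamma\times S^1\subset F\times S^1\subset\partial X$. We write~$X_K$ for the exterior of a knot~$K$ and~$\pi(K)$ for its group. Our commutators are~$[x,y]=xyx^{-1}y^{-1}$.

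\subsection{Wirtinger presentations}
A \emph{Wirtinger presentation} is a finite presentation in which each relation has the form~$m=wm'w^{-1}$, for generators~$m,m'$ and a word~$w$. We require that the graph with one edge from~$m$ to~$m'$ for each relation is connected. The group then has abelianisation~$\Z$ and is normally generated by any one generator. We use two classical constructions, see~\cite{Simon,Boyle} and~\cite[Section~6.2]{GS}.

\begin{enumerate}
\item[(R)] Take one disc for each generator. For each relation, join the discs of~$m$ and~$m'$ by an orientation-compatible band that passes through the discs as prescribed by~$w$. Add bands with trivial relations until the boundary is connected. This gives a ribbon surface whose exterior has the presented group, and the knot group surjects onto this group.
\item[(T)] Given a smooth surface, adding a distant unknotted sphere adds a free meridian generator. Attaching an orientation-compatible tube along a suitable arc adds any prescribed relation~$m=wm'w^{-1}$ between meridians. Neither operation changes the boundary knot.
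\end{enumerate}

\subsection{The coefficients}
Let
\[D=\langle a,\mu\mid a^5=1,\ \mu a\mu^{-1}=a^{-1}\rangle,\qquad \tau=\mu^2.\]
The element~$\tau$ is central. Let~$\varepsilon$ be the~$D$-module~$\F_5$ on which~$a$ acts by~$1$ and~$\mu$ by~$-1$. Fix a primitive fifth root of unity~$\zeta\in\F_{31}$, and let~$V$ be the~$D$-module~$\F_{31}^2$ given by
\[a\mapsto\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix},\qquad \mu\mapsto\begin{pmatrix}0&2\\1&0\end{pmatrix}.\]
Both~$V$ and its dual~$V^*$ are absolutely simple, and~$\tau$ acts on them by~$2$ and~$2^{-1}$, respectively. Note that~$2$ has order five modulo~$31$. We set
\[H=(V\oplus V^*)\rtimes D.\]
This group is normally generated by~$\mu$, has abelianisation~$\Z$ and has a finite commutator subgroup. The centraliser of~$\mu$ in~$H$ is~$\langle\mu\rangle$.

The Heisenberg group is the set~$\F_{31}\times V\times V^*$ with the product
\[(c,v,y)(c',v',y')=(c+c'+y'(v),\,v+v',\,y+y').\]
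The group~$D$ acts on it through~$V$ and~$V^*$. The semidirect product~$\widehat H$ is a central extension of~$H$ by~$\F_{31}$. The element~$\mu^{10}$ is central in~$\widehat H$, and~$\widehat H/\langle\mu^{10}\rangle$ is solvable of order~$50\cdot31^5$.

Put~$q(t)=(t^2-2)(2t^2-1)$ and
\[S=\F_5\times\F_{31}[D]/(q(\mu)).\]
We regard~$S$ as a quotient ring of~$\Z[D]$, the first factor being given by~$\varepsilon$. It inherits the involution~$x\mapsto x^{-1}$ of~$D$. It is semisimple, since its second factor is a quotient of~$\F_{31}[D/\langle\mu^{10}\rangle]$. The elements~$2$ and~$\mu-1$ are invertible in~$S$.

A \emph{test module} is a finite-dimensional module over one of the two factors of~$S$. The modules~$\varepsilon\cong\varepsilon^*$ and~$V$ are test modules, and so is the dual of any test module. If~$\theta$ is a test module of characteristic~$31$, then~$\tau-1$ acts invertibly on it, so all homology and cohomology of~$D$ with coefficients in~$\theta$ vanishes. Inflation and restriction therefore give
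\begin{equation}
\label{cohH}
\HH^1(H;\varepsilon)=\HH^1(D;\varepsilon)=\F_5,\qquad \HH^1(H;\theta)=\mathrm{Hom}_D(V\oplus V^*,\theta).
\end{equation}

\subsection{Twisted Betti numbers}
We write~$h^i$ for the dimension of~$\HH^i$, and~$h^1(K;\theta)$ for~$h^1(\pi(K);\theta)$. When~$\mu-1$ acts invertibly, each class in~$\HH^1$ has a unique cocycle representative that vanishes on~$\mu$. We always use this representative.

\begin{lem}
\label{betti}
Let~$X$ be the exterior of a surface~$F$ of genus~$g$ with boundary~$K$, and let~$\pi_1(X)\to D$ send a meridian to~$\mu$. For every test module~$\theta$, we have
\[h^1(K;\theta)\le 2g\dim\theta+h^1(X;\theta)+h^1(X;\theta^*).\]
Equality holds if~$\HH^2(X,\partial X;\theta)\to\HH^2(X;\theta)$ is zero.
\end{lem}

\begin{proof}
Since~$\mu-1$ is invertible, the spaces~$F\times S^1$ and~$\partial F\times S^1$ are acyclic. Hence~$\HH^*(\partial X;\theta)=\HH^*(X_K;\theta)$. For the same reason, all groups~$\HH^0$ vanish. Let~$r$ be the rank of the map in the statement. The exact sequence of the pair gives
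\[h^1(K;\theta)=h^1(X;\theta)-h^1(X,\partial X;\theta)+h^2(X,\partial X;\theta)-r.\]
By duality,~$h^3(X,\partial X;\theta)=h^1(X;\theta^*)$ and~$h^4(X,\partial X;\theta)=0$. The Euler characteristic of the pair is therefore
\[2g\dim\theta=-h^1(X,\partial X;\theta)+h^2(X,\partial X;\theta)-h^1(X;\theta^*).\]
The two equations imply the lemma.
\end{proof}

\begin{lem}
\label{ribbon}
Let~$\Pi$ be a group with a Wirtinger presentation, and let~$\Pi\to D$ be an epimorphism that sends a generator to~$\mu$. The surface in~\textup{(R)} can be chosen so that equality holds in Lemma~\ref{betti} for all test modules.
\end{lem}

\begin{proof}
Let~$X$ be the exterior of the surface. Since~$S$ is semisimple, it suffices by duality to make the intersection form on~$\HH_2(X;S)$ vanish.

The manifold~$X$ has one~$0$-handle, a~$1$-handle for each disc and a~$2$-handle for each of the~$b$ bands. The~$i$-th attaching circle runs along the~$i$-th band, around a meridian, back along the band and around a second meridian. Thus~$\HH_2(X;S)$ is a submodule of the chain module~$S^b$. It is a direct summand, so the intersection form is the restriction of a Hermitian~$b\times b$ matrix~$\Lambda$ over~$S$.

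Now lead a finger of the~$i$-th band along an arc and pass it through the~$j$-th band, where~$i=j$ is allowed. This changes neither the abstract surface nor the relators, and so it does not change the chain complex. The framed attaching link changes by a regular homotopy, and the intersection form changes by the intersection matrix of the trace of this homotopy. The trace has four double points, one for each pair of strands. The two strands along a band are oppositely oriented, and their group elements differ by a meridian. Hence we may replace~$\Lambda$ by~$\Lambda+T+\overline T^{\top}$, where the only nonzero entry of~$T$ is
\[T_{ij}=\pm(m_i-1)\,x\,(m_j^{-1}-1).\]
Here~$m_i$ and~$m_j$ are fixed conjugates of~$\mu$. The sign and the element~$x\in D$ can be prescribed by the choice of the arc and of the crossing.

The two outer factors are units of~$S$, and~$D$ spans~$S$ additively. By repeating the move, we can therefore add~$T+\overline T^{\top}$ for any matrix~$T$ over~$S$. We take~$T=-\Lambda/2$.
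\end{proof}

\section{Proof of Theorem~\ref{main}}
\label{proof}

The algebraic heart of the proof is the following proposition.

\begin{prop}
\label{model}
There exist a finitely presented solvable group~$G\supset H$, a smooth surface in~$B^4$ of some genus~$g$, with boundary~$K$ and exterior~$X$, and an epimorphism~$\phi\colon\pi_1(X)\to G$ with perfect kernel, such that
\begin{enumerate}
\item[(i)] $\phi$ sends~$\pi(K)$ onto~$H$ and a meridian of~$K$ to~$\mu$,
\item[(ii)] $h^1(K;\theta)\ge2g\dim\theta+h^1(H;\theta)+h^1(H;\theta^*)$ for all test modules~$\theta$.
\end{enumerate}
\end{prop}

Our examples are satellites of sums of copies of~$K$. Let~$L$ and~$J$ be knots, and let~$\eta=\eta_1\cup\dots\cup\eta_s\subset S^3\setminus L$ be a link that is trivial in~$S^3$. Replace a tubular neighbourhood of each~$\eta_i$ by~$X_J$, exchanging meridians and longitudes. The resulting manifold is again~$S^3$, and~$L$ becomes a knot~$L(\eta,J)$. Abelianising the copies of~$\pi(J)$ defines an epimorphism~$\pi(L(\eta,J))\to\pi(L)$.

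The next proposition provides the upper bound. It combines the four-dimensional plus construction~\cite[Section~11.1]{FQ} with a satellite construction used for discs by Cochran, Friedl and Teichner~\cite{FT,CFT}.

\begin{prop}
\label{upper}
Let~$X$ be the exterior of a smooth surface~$F$ of genus~$g$ with boundary~$K$. Let~$\phi\colon\pi_1(X)\to G$ be an epimorphism with perfect kernel onto a finitely presented solvable group. If~$\phi(\eta_i)=1$ for all~$i$ and~$J$ has Arf invariant zero, then~$\gtop(K(\eta,J))\le g$.
\end{prop}

A suitable choice of~$J$ restricts the homotopy-ribbon surfaces.

\begin{prop}
\label{lower}
Given~$L$,~$\eta$ and integers~$g'\ge0$ and~$d\ge2$, there is a knot~$J$ of Arf invariant zero with the following property. Let~$X$ be the exterior of a homotopy-ribbon surface of genus~$g'$ for~$L(\eta,J)$, and let~$\psi$ be a homomorphism from~$\pi_1(X)$ to a solvable group of order dividing~$d$. Then the restriction of~$\psi$ to~$\pi(L(\eta,J))$ factors through~$\pi(L)/\langle\langle\eta_1,\dots,\eta_s\rangle\rangle$.
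\end{prop}

We first deduce the theorem and then prove the three propositions.

\begin{proof}[Proof of Theorem~\ref{main}]
Take~$K$ and~$g$ from Proposition~\ref{model}. The kernel of~$\pi(K)\to H$ is normally generated by finitely many curves. After crossing changes among them, they form a link~$\eta$ that is trivial in~$S^3$. Let~$L$ be the connected sum of~$n$ copies of~$K$, each with its copy of~$\eta$. The quotient of~$\pi(L)$ by all these curves is the amalgam of~$n$ copies of~$H$,
\[H_n=H*_{\langle\mu\rangle}\dots*_{\langle\mu\rangle}H.\]
Let~$k$ be the largest integer with~$5k<n$. Choose~$J$ by Proposition~\ref{lower}, with~$g'=gn+k$ and~$d=50\cdot31^5$, and let~$K_n$ be the resulting satellite of~$L$. It is the sum of~$n$ copies of~$K(\eta,J)$, so~$\gtop(K_n)\le gn$ by Proposition~\ref{upper}.

Suppose that~$\ghr(K_n)<gn+n/5$. After adding trivial handles, we obtain a homotopy-ribbon surface of genus~$gn+k$. Let~$X$ be its exterior.

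Consider a homomorphism~$\alpha\colon\pi_1(X)\to D$ that sends the meridian to~$\mu$ and whose restriction to~$\pi(K_n)$ factors through~$H_n$. Let~$\theta$ be one of~$\varepsilon,V,V^*$, regarded as a coefficient system by means of~$\alpha$. Since the surface is homotopy ribbon,~$\HH^1(X;\theta)$ injects into~$\HH^1(\pi(K_n);\theta)$. A cocycle on~$\pi_1(X)$ defines a homomorphism to~$\varepsilon\rtimes\Z/2$ if~$\theta=\varepsilon$, and to~$\theta\rtimes D/\langle\mu^{10}\rangle$ otherwise. These groups are solvable of order dividing~$d$, so Proposition~\ref{lower} gives
\[\HH^1(X;\theta)\subset\HH^1(H_n;\theta).\]

The group~$\langle\mu\rangle$ is~$\theta$-acyclic. Hence the first cohomology groups of~$H_n$ and of~$\pi(L)$ are direct sums over the~$n$ factors. On the~$j$-th factor,~$\alpha$ is the projection~$H\to D$ followed by an endomorphism~$a\mapsto a^{c_j}$,~$\mu\mapsto\mu$. So~$\theta$ restricts to a test module on each factor. As~$\pi(K_n)$ surjects onto~$\pi(L)$, Proposition~\ref{model} yields
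\[h^1(K_n;\theta)\ge2gn\dim\theta+h^1(H_n;\theta)+h^1(H_n;\theta^*).\]
Together with Lemma~\ref{betti}, this gives
\begin{equation}
\label{codim}
h^1(X;\theta)+h^1(X;\theta^*)\ge h^1(H_n;\theta)+h^1(H_n;\theta^*)-2k\dim\theta.
\end{equation}

First let~$\alpha$ be the abelianisation~$\pi_1(X)\to\langle\mu\rangle$, and let~$\theta=\varepsilon$. By~\eqref{cohH} and~\eqref{codim}, the subspace~$\HH^1(X;\varepsilon)\subset\F_5^n$ has dimension at least~$n-k$. It therefore projects onto some~$n-k$ coordinates, and so contains a vector~$(c_1,\dots,c_n)$ with at least~$n-k$ entries equal to~$1$. This class defines a new homomorphism~$\alpha\colon\pi_1(X)\to\varepsilon\rtimes\langle\mu\rangle=D$, which has the exponents~$c_j$.

Now use the new~$\alpha$, and let~$\theta=V$. Let~$l\ge n-k$ be the number of indices~$j$ with~$c_j=\pm1$. By~\eqref{cohH}, each such factor contributes one dimension to~$\HH^1(H_n;V)$ and one to~$\HH^1(H_n;V^*)$. The other factors contribute nothing, since there~$a$ does not have the eigenvalue~$\zeta$. As~$l>4k$, inequality~\eqref{codim} gives
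\[h^1(X;V)+h^1(X;V^*)\ge2l-4k>l.\]
Hence there are classes in~$\HH^1(X;V)$ and in~$\HH^1(X;V^*)$ that are nonzero on one and the same factor. Together with~$\alpha$, they define a homomorphism
\[\beta\colon\pi_1(X)\to(V\oplus V^*)\rtimes D=H\]
that sends the meridian to~$\mu$. On that factor,~$\beta$ induces an endomorphism of~$H$. By~\eqref{cohH}, it maps~$V$ onto~$V$ and~$V^*$ onto~$V^*$.

The obstruction to lifting~$\beta$ to~$\widehat H$ lies in~$\HH^2(X;\F_{31})=\mathrm{Hom}(\HH_2(X),\F_{31})$.The group~$\HH_2(X)$ is generated by tori that contain a meridian, and the centraliser of~$\mu$ in~$H$ is infinite cyclic. So on each of these tori,~$\beta$ factors through~$\Z$. The obstruction therefore vanishes, and~$\beta$ lifts.

Apply Proposition~\ref{lower} to the resulting map~$\pi_1(X)\to\widehat H/\langle\mu^{10}\rangle$. On the chosen factor, it induces a homomorphism defined on~$H$. The image of~$V\oplus V^*\subset H$ is an abelian subgroup of the Heisenberg group that projects onto~$V\oplus V^*$. There is no such subgroup, which is the desired contradiction.
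\end{proof}

For Proposition~\ref{upper}, we need two results from the literature. We denote the equivariant intersection form by~$\lambda$.

\begin{enumerate}
\item[(A)] (Freedman; see Powell, Ray and Teichner~\cite[Sections~1.1 and~2.1]{PRT}.) Let~$W$ be a connected, oriented~$4$-manifold with solvable fundamental group. Suppose that~$a_1,\dots,a_r,b_1,\dots,b_r\in\pi_2(W)$ satisfy~$\lambda(a_i,a_j)=\lambda(b_i,b_j)=0$ and~$\lambda(a_i,b_j)=\delta_{ij}$. Then~$W$ is homeomorphic to~$W'\#\,r(S^2\times S^2)$ for some~$W'$.
\item[(B)] (See Feller and Lewark~\cite[Section~1]{FL2}.) For some~$m$, a knot of Arf invariant zero bounds a null-homologous locally flat disc in~$B^4\#\,m(S^2\times S^2)$ whose complement has fundamental group~$\Z$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{upper}]
Choose disjoint circles~$\gamma_1,\dots,\gamma_p$ in the interior of~$X$ that normally generate~$\ker\phi$. Perform surgery on them, with framings for which the spin structure extends. The result~$X_1$ has fundamental group~$G$, and the belt spheres~$a_i$ satisfy~$\lambda(a_i,a_j)=0$.

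Since~$\ker\phi$ is perfect, the~$G$-cover of~$X\setminus\bigcup\gamma_i$ has trivial first homology. So a lift of a push-off of~$\gamma_i$ bounds a~$2$-chain in this cover. Capping the chain with the surgery disc gives a class~$b_i\in\HH_2(X_1;\Z[G])=\pi_2(X_1)$. With respect to~$a_1,\dots,a_p,b_1,\dots,b_p$, the form~$\lambda$ has the matrix
\[\begin{pmatrix}0&I\\I&\ast\end{pmatrix}.\]
As~$X_1$ is spin, the last block can be written as~$T+\overline T^{\top}$. Subtracting combinations of the~$a_j$ from the~$b_i$ makes it zero.

Let~$W_J$ be the exterior of a disc for~$J$ as in~(B). Then~$\chi(W_J)=2m$, and~$\HH_2(W_J)$ is hyperbolic of rank~$2m$. It is generated by spheres, because~$\pi_1(W_J)=\Z$. The boundary of~$W_J$ is the union of~$X_J$ and a solid torus whose core is a meridian of~$J$. For each~$i$, glue a copy of~$W_J$ to~$X_1$ by identifying this solid torus with a zero-framed neighbourhood of~$\eta_i$.

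The resulting manifold~$X_2$ has fundamental group~$G$ and boundary~$X_{K(\eta,J)}\cup(F\times S^1)$. Each~$\pi_1(W_J)$ maps trivially to~$G$, since~$\phi(\eta_i)=1$. So the hyperbolic bases from the copies of~$W_J$ remain hyperbolic over~$\Z[G]$. They are orthogonal to each other and to the~$a_i$ and~$b_i$. By~(A),
\[X_2\cong X_3\#\,(p+sm)(S^2\times S^2),\qquad\text{where }\chi(X_3)=\chi(X).\]

The manifold~$X_3\cup(F\times D^2)$ has boundary~$S^3$ and Euler characteristic one. It is simply connected, because a meridian normally generates~$G$. Thus it is contractible, and it is homeomorphic to~$B^4$ by~\cite{Free}. In this ball,~$F\times\{0\}$ is a locally flat surface of genus~$g$ with boundary~$K(\eta,J)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
Let~$J$ be the sum of~$2r$ copies of a knot with Seifert matrix~$\left(\begin{smallmatrix}1&1\\0&d^2\end{smallmatrix}\right)$, where~$r$ is chosen below. Its Arf invariant is zero, and its Alexander module is annihilated by~$d^2(t-1)^2+t$. If~$\omega^d=1$ and~$\omega\ne1$, then~$d^2|1-\omega|^2>1$. So~$\Delta_J(\omega)\neq0$, and the Levine--Tristram signature is~$\sigma_\omega(J)=4r$.

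The Alexander module of~$J$ has no nonzero quotient of exponent dividing~$d$, since on such a quotient the above polynomial acts as~$t$. Therefore every solvable quotient of~$\pi(J)$ of order dividing~$d$ is abelian.

Let~$Y=X_L\cup(\Sigma\times S^1)$, where~$\Sigma$ has genus~$g'$ and its boundary is glued to a longitude. The manifold~$\partial X$ is obtained from~$Y$ by inserting the copies of~$X_J$. Let~$Q$ be the image of~$\psi$. By the previous paragraph,~$\psi|_{\partial X}$ is induced by an epimorphism~$\psi_0\colon\pi_1(Y)\to Q$. Let~$d_i$ be the order of~$\psi_0(\eta_i)$. We must show that all~$d_i$ equal one.

We use the~$\rho$-invariant, with tildes denoting~$Q$-covers. It equals~$\sigma(\widetilde W)/|Q|-\sigma(W)$ for any topological null-bordism~$W$ over~$Q$, see~\cite[Section~5]{COT}. The satellite formula~\cite[Lemma~2.3]{CHL},~\cite[Lemma~8.7]{ChaOrr} states that, up to an overall sign,
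\[\rho(\partial X,\psi)-\rho(Y,\psi_0)=\sum_{i}\frac1{d_i}\sum_{\omega^{d_i}=1}\sigma_\omega(J).\]
The right-hand side is at least~$2r$ if some~$d_i$ exceeds one.

Since the surface is homotopy ribbon,~$\HH_1(\widetilde X,\partial\widetilde X)=0$. Hence~$b_3(\widetilde X)=0$ and~$b_1(\widetilde X)\le b_1(\partial\widetilde X)$. Moreover,~$b_1(\partial\widetilde X)=b_1(\widetilde Y)$, because the~$d_i$-fold cyclic covers of~$X_J$ are rational homology circles. It follows that
\[|\rho(\partial X,\psi)|\le b_2(X)+\frac{b_2(\widetilde X)}{|Q|}\le4g'+b_1(\widetilde Y).\]
There are only finitely many pairs~$(Q,\psi_0)$, and they do not depend on~$r$ or~$X$. It suffices to choose~$r$ such that~$2r>4g'+b_1(\widetilde Y)+|\rho(Y,\psi_0)|$ for all of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
We embed~$H$ in a group~$\Gamma$ in which its second homology dies, and obtain~$G$ as a central extension of~$\Gamma$. We then impose the relations of~$G$, up to a perfect subgroup, by tubes whose genus is fully accounted for in~(ii).
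\smallskip

\noindent
\emph{Step 1: the group~$\Gamma$.}
Fix a nonzero~$x\in V$ and define the~$D$-modules
\[B=\frac{V\oplus\Z[D]\,u}{\langle(\tau-2)u-(\mu-1)x\rangle},\qquad A=B\oplus V^*.\]
The ring~$\Z[D]$ is free of rank ten over~$\Z[\tau^{\pm1}]$. So~$V$ embeds in~$B$, and~$B/V\cong\Z[\frac12]^{10}$, with~$\tau$ acting by~$2$. In particular,~$\tau-1$ is invertible on~$A$. Since~$V$ is simple, we have~$V\subset(\tau-2)B$.

Let~$\Gamma=A\rtimes D\supset H$. This group is solvable and has abelianisation~$\Z$. It is finitely presented, because its quotient by the finite group~$V\oplus V^*$ contains an ascending HNN extension of~$\Z^{10}$ with finite index.

The map~$\HH_2(H)\to\HH_2(\Gamma)$ is zero. Indeed,~$\HH_2(D)$ and~$\HH_1(D;V\oplus V^*)$ vanish, so~$\HH_2(H)$ is generated by the image of~$\bigwedge^2(V\oplus V^*)$. It suffices to show that this group dies in~$\bigwedge^2A$ modulo~$\tau-1$. On~$\bigwedge^2V$ and~$\bigwedge^2V^*$, the element~$\tau-1$ is invertible. For~$v=(\tau-2)b\in V$ and~$y\in V^*$, we have
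\[v\wedge y=\tau b\wedge y-b\wedge2y=(\tau-1)(b\wedge2y).\]

\noindent
\emph{Step 2: the group~$G$.}
The conjugacy class of~$\mu$ in~$H$ is finite. Let~$\Pi_0$ have one generator~$m_h$ for each~$h$ in this class, and the Wirtinger relations~$m_hm_{h'}m_h^{-1}=m_{hh'h^{-1}}$. We write~$\mu$ for~$m_\mu$. The kernel~$Z_0$ of the epimorphism~$\Pi_0\to H$ commutes with all generators, so it is central.

Choose a lift~$\tilde x\in\Pi_0$ of~$x$. Let~$\Pi_1$ be obtained from~$\Pi_0$ by adding a generator~$m$ and the relation
\begin{equation}
\label{newrel}
m=(\tilde x\mu^2m^{-2})\,\mu\,(\tilde x\mu^2m^{-2})^{-1}.
\end{equation}
If~$m=u\mu$, with~$u$ and~$x$ in an abelian normal subgroup, this relation reads~$u=(1-\mu)(x-(1+\mu)u)$. This is the defining relation of~$B$. We obtain an epimorphism~$\Pi_1\to\Gamma$, whose kernel we call~$N$. Define
\[P=[\Pi_1,N],\qquad G=\Pi_1/P,\qquad Z=N/P.\]
Then~$G$ is a central extension of~$\Gamma$ by the finitely generated group~$Z$, so it is solvable and finitely presented. By the five-term exact sequence,~$\HH_2(H)\to Z_0$ is onto. By naturality of this sequence and Step~1, the map~$Z_0\to Z$ is trivial. Hence the image of~$\Pi_0$ in~$G$ is a copy of~$H$.

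We record an observation. Let~$E$ be an intermediate quotient of~$\Pi_1\to\Gamma$ in which~$Z_0$ is trivial, and let~$A_E$ be the kernel of~$E\to D$. The abelianisation of~$A_E$ is a~$D$-module generated by~$V\oplus V^*$ and~$u=m\mu^{-1}$. It satisfies the defining relation of~$B$ by~\eqref{newrel}. Therefore
\begin{equation}
\label{abel}
A_E/[A_E,A_E]\longrightarrow A\quad\text{is an isomorphism.}
\end{equation}
In particular,~$[A_G,A_G]=Z$, and~$A_G$ is nilpotent.
\smallskip

\noindent
\emph{Step 3: the missing relations.}
The group~$M=P/[P,P]$ is a finitely generated~$\Z[G]$-module. It is generated by the classes of the elements~$[\nu,\mu]$ with~$\nu\in N$, since~$\mu$ normally generates~$\Pi_1$. Consider the ideal
\[\mathfrak a=\bigl(155,\ 31(t+1),\ 5q(t)\bigr)\subset\Z[t].\]
Every~$f\in\mathfrak a$ satisfies~$f(\mu)=0$ in~$S$. The last two generators take the coprime values~$62$ and~$-5$ at~$t=1$. So~$\mathcal F=\{f\in\mathfrak a:f(1)=1\}$ is nonempty, and it follows that~$\mathcal F$ spans~$\mathfrak a$ additively.
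\smallskip

\noindent
\textbf{Claim}. \emph{The elements~$f(\mu)\cdot[\nu,\mu]$ with~$f\in\mathcal F$ and~$\nu\in N$ generate~$M$.}
\smallskip

Suppose not. Then~$M$ has a simple quotient~$\Theta$ in which~$\mathfrak a$, acting through~$\mu$, annihilates every~$[\nu,\mu]$. Some~$w=[\nu,\mu]$ is nonzero in~$\Theta$, so~$\Theta$ has characteristic~$5$ or~$31$. For~$\nu\in P$, the class of~$[\nu,\mu]$ is~$(1-\mu)\nu$. Hence~$\mathfrak a$ annihilates~$(\mu-1)\Theta$. We first identify~$\Theta$.

In characteristic~$5$, we get~$(\mu+1)(\mu-1)\Theta=0$, so~$\tau$ acts trivially. The image of~$A_G$ in~$\mathrm{Aut}(\Theta)$ is nilpotent, and its abelianisation is a quotient of~$A/(\tau-1)A=0$. So this image is trivial, and~$\Theta$ is a simple~$D$-module. Recall that a finite normal~$p$-subgroup acts trivially on a simple module of characteristic~$p$. Thus~$a$ acts trivially, and~$\mu w=-w$ gives~$\Theta=\varepsilon$.

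In characteristic~$31$, we get~$(\tau-1)(\tau-2)(2\tau-1)\Theta=0$, so~$\tau^5$ acts trivially. As~$2^5-1=31$, the quotient~$A/(\tau^5-1)A$ is a finite~$31$-group. The nilpotent image of~$A_G$ is then a finite normal~$31$-subgroup, so again~$\Theta$ is a simple~$D$-module. The central element~$q(\mu)$ annihilates~$w$, so~$\tau$ acts on~$\Theta$ by~$2$ or by~$2^{-1}=16$.

In both cases,~$A_G$ acts trivially on~$\Theta$ and~$\mu-1$ acts invertibly. Let~$E$ be the quotient of~$\Pi_1$ by the kernel of~$P\to\Theta$. It is an extension of~$G$ by~$\Theta$. The image of~$Z_0$ in~$E$ lies in~$\Theta$ and commutes with~$\mu$, so it is trivial. By~\eqref{abel}, the lower central series of~$A_E$ satisfies
\[\gamma_1/\gamma_2=A,\qquad \gamma_2/\Theta=Z,\qquad\gamma_3\subset\Theta.\]
Since~$\Theta$ is simple,~$\gamma_3$ is either trivial or equal to~$\Theta$.

If~$\gamma_3$ is trivial, then~$\Theta$ is a simple subquotient of~$\bigwedge^2A$. The element~$\tau$ acts on~$\bigwedge^2(B/V)$ by~$4$. The kernel of~$\bigwedge^2A\to\bigwedge^2(B/V)$ is a finite vector space over~$\F_{31}$, on which the eigenvalues of~$\tau$ are among~$4$,~$1$ and~$4^{-1}=8$. None of the possibilities for~$\Theta$ occurs.

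So~$\gamma_3=\Theta$. The triple commutator~$\{b_1,b_2,b_3\}=[[b_1,b_2],b_3]$ is then a nonzero~$D$-equivariant trilinear map~$A^3\to\Theta$ that satisfies the Jacobi identity. Because~$Z$ is central in~$G$, we also have
\begin{equation}
\label{inv}
\{\delta b_1,\delta b_2,b_3\}=\{b_1,b_2,b_3\}\qquad\text{for all }\delta\in D.
\end{equation}
In particular, the map is~$D$-linear in~$b_3$. This excludes~$\Theta=\varepsilon$, since~$\tau-1$ is invertible on~$A$ and zero on~$\varepsilon$. So the map is defined on~$A/31A=\overline B\oplus V^*$, where~$\overline B=B/31B$.

The only eigenvalue of~$\tau$ on~$\overline B$ is~$2$, and the only one on~$V^*$ is~$2^{-1}$. The element~$a$ is diagonalisable on both summands. Let~$b_1,b_2$ be eigenvectors of~$a$, each lying in one of the summands. By~\eqref{inv}, the map~$\{b_1,b_2,\cdot\}$ vanishes unless they lie in different summands and have inverse eigenvalues.

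It therefore remains to consider~$\{b,y,z\}$, where~$b\in\overline B$ and~$y\in V^*$ have the eigenvalues~$\zeta^{\pm1}$ and~$\zeta^{\mp1}$, and~$z$ is an eigenvector in one of the summands. Replacing~$(b,y)$ by~$(\mu b,\mu y)$ exchanges the two distinct eigenvalues and does not change~$\{b,y,z\}$. We may thus assume that whichever of~$b$ and~$y$ lies in the other summand than~$z$ does not have the eigenvalue inverse to that of~$z$. Then~$\{y,z,b\}=\{z,b,y\}=0$, and the Jacobi identity gives~$\{b,y,z\}=0$. So the trilinear map is zero. This contradiction proves the claim.
\smallskip

\noindent
\emph{Step 4: the surface.}
By the claim,~$M$ is generated by finitely many elements~$f_i(\mu)\cdot[\nu_i,\mu]$, where~$i=1,\dots,g_1$. Write~$f_i=1-(1-t)\sum_je_{ij}t^j$. Let~$\Pi$ be obtained from~$\Pi_0$ by adding generators~$m_i'$ and the relations
\begin{equation}
\label{frel}
m_i'=v_i\mu v_i^{-1},\qquad\text{where}\quad v_i=\prod_j\mu^jz_i^{e_{ij}}\mu^{-j}\quad\text{and}\quad z_i=m_i'\mu^{-1}.
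\end{equation}
If~$z_i$ lies in an abelian normal subgroup, then~\eqref{frel} reads~$f_i(\mu)z_i=0$.

Map~$\Pi$ onto~$H$ by sending every~$z_i$ to~$1$. Since~$f_i(\mu)$ annihilates every test module~$\theta$, a cocycle on~$\Pi_0$ extends to~$\Pi$ with arbitrary values on the~$z_i$. Hence
\[h^1(\Pi;\theta)\ge g_1\dim\theta+h^1(H;\theta).\]
Apply Lemma~\ref{ribbon} to~$\Pi$. We obtain a ribbon surface of some genus~$g_0$, whose boundary we call~$K$. With~$g=g_0+g_1$, we have
\begin{align*}
h^1(K;\theta)&=2g_0\dim\theta+h^1(\Pi;\theta)+h^1(\Pi;\theta^*)\\
&\ge2g\dim\theta+h^1(H;\theta)+h^1(H;\theta^*).
\end{align*}
This is~(ii).

Finally, we use~(T). Add a sphere with meridian~$m$ and connect it to the surface by a tube that realises~\eqref{newrel}. Then attach~$g_1$ further tubes that realise~$m_i'=\nu_i\mu\nu_i^{-1}$, that is,~$z_i=[\nu_i,\mu]$. The result is a smooth surface of genus~$g$ with boundary~$K$. Let~$X$ be its exterior.

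Eliminating the generators~$m_i'$ shows that~$\pi_1(X)$ is the quotient of~$\Pi_1$ by the relators~\eqref{frel}, with~$[\nu_i,\mu]$ substituted for~$z_i$. These relators lie in~$P$, so we obtain an epimorphism~$\phi\colon\pi_1(X)\to G$. Their classes in~$M$ are the generators~$f_i(\mu)\cdot[\nu_i,\mu]$, so the kernel of~$\phi$ is perfect. The knot group surjects onto~$\Pi$, and the induced map~$\Pi\to G$ kills the~$z_i$ and sends~$\Pi_0$ onto~$H$. This proves~(i).
\end{proof}

\end{document}
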